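\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\KK{\mathbb{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vecspan}{span}
\DeclareMathOperator{\Det}{Det}
\newcommand{\ncrank}{\mathop{\rm nc\mbox{-}rank}}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\title{Capacity scaling for the degree of\\ noncommutative determinants and\\
the complexity of Brascamp-Lieb polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

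\begin{document}
\maketitle

\begin{abstract}
We study the maximum degrees of minors of a noncommutative symbolic matrix
\[
A^{\{\mu\}}[c] := \sum_{k=1}^m A_k \otimes X_k\, t^{c_k},
\]
where $A_k$ are matrices over a field $\KK$, $c_k$ are integer weights, and $X_k$ are matrices of noncommutative variables whose sizes are prescribed by a capacity vector $\mu$. Since $\mu$ is written in binary, this matrix may be exponentially large. Hirai, Iwamasa, Oki, and Soma gave a strongly polynomial algorithm for unit capacities. We give one for arbitrary capacities, where operations in $\KK$ have unit cost. It yields strongly polynomial algorithms, in the same model, for King's semistability of quiver representations and for linear optimization over Brascamp-Lieb polytopes of any rank. We also determine the bit complexity of membership in Brascamp-Lieb polytopes over $\QQ$. The problem is in RP, and it is many-one equivalent to the complement of arithmetic circuit identity testing. The equivalence holds already for rank $3$, whereas rank $2$ is known to be in P.
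\end{abstract}

\noindent
Keywords: Noncommutative Edmonds' problem, Dieudonn\'e determinant, capacity scaling, quiver representation, Brascamp-Lieb polytope, polynomial identity testing.

\medskip\noindent
MSC classifications: 90C27, 68Q25, 68Q17

\section{Introduction}
The step from the assignment problem to the transportation problem is a classical one in combinatorial optimization. A vertex of capacity $\mu$ can be replaced by $\mu$ copies, so the min-max theorems carry over at once. The algorithms do not, because the copies are exponentially many when $\mu$ is written in binary. Polynomial time was reached by the scaling method of Edmonds and Karp~\cite{EK}, and strongly polynomial time by Tardos; see~\cite{Tardos}.

This paper takes the same step in algebraic combinatorial optimization. There, bipartite matching is generalized to the computation of the {\em noncommutative rank (nc-rank)} of a matrix $A=\sum_k A_kx_k$, which is possible in polynomial time~\cite{GGOW20,HamadaHirai,IQS}. The assignment problem is generalized to the computation of the degree of the Dieudonn\'e determinant of $A[c]=\sum_k A_kt^{c_k}x_k$~\cite{Hirai19,HiraiIkeda}. Hirai, Iwamasa, Oki, and Soma~\cite{HIOS} proved a duality theorem for the maximum degree $\varDelta_\ell(A[c])$ of the $\ell\times\ell$ minors, and computed it in strongly polynomial time by an algebraic Hungarian method. The analogue of the transportation problem arises when each block $v$ of rows or columns is repeated $\mu_v$ times, with new variables in every copy. Applied to the resulting matrix $A^{\{\mu\}}[c]$, their algorithm is only pseudo-polynomial in $\mu$.

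The capacitated problem is of interest even without weights, since it contains the membership problem of {\em Brascamp-Lieb polytopes (BL-polytopes)}. Garg, Gurvits, Oliveira, and Wigderson~\cite{GGOW18} solved the latter in time polynomial in the common denominator $d$ of the query point, and asked whether $d$ can be replaced by $\log d$. For matrices of rank $2$, Franks, Soma, and Goemans~\cite{FSG} placed membership in NP $\cap$ coNP, and \cite{HIOS} placed it in P. For general rank, there are approximate membership algorithms polynomial in $1/\varepsilon$~\cite{BFGOWW}. Recently Hirai~\cite{Hirai26} gave an additive FPTAS for the associated packing LP, and noted that exact membership was known neither to be NP-hard nor to be solvable in polynomial time.

Our results are as follows. Section~\ref{sec:prelim} sets up the capacitated problem and its dual. In Section~\ref{sec:main} we prove the main theorem (Theorem~\ref{thm:main}): {\em $\varDelta_\ell(A^{\{\mu\}}[c])$ is computed deterministically with a number of field operations that is polynomial in the size of $A$ and independent of $\mu$, $c$, and $\ell$.} The core is a capacity-scaling algorithm. Each of its phases would double the size of the instance. We show that the instance can be compressed back to a fixed polynomial size without changing the small values of its cut function. The same algorithm optimizes a binary weight over the subrepresentations of any quiver representation (Corollary~\ref{cor:quiver}).

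In Section~\ref{sec:appl} we apply this to fractional subspace packing and to BL-polytopes of arbitrary rank. Separation and linear optimization are strongly polynomial in field operations, and over $\QQ$ they are solvable in randomized polynomial time in the bit model (Theorem~\ref{thm:packing}). It is natural to ask for a deterministic algorithm in the bit model as well. We do not give one, but we identify the obstacle exactly (Theorem~\ref{thm:BL}): {\em membership in BL-polytopes is many-one equivalent to the complement of arithmetic circuit identity testing, already for rank $3$.} So the question of~\cite{GGOW18} has a positive answer for randomized algorithms, and the rank-$2$ theorem of \cite{HIOS} extends to rank $3$, or to all ranks, if and only if identity testing is in P.

We have not optimized the degrees of our polynomial bounds. For unit capacities the Hungarian method of \cite{HIOS} remains preferable.

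\paragraph{Related work and literature.}
Iwamasa, Oki, and Soma~\cite{IOS} decide King's semistability~\cite{King} for acyclic quivers in time pseudo-polynomial in the weight, and in strongly polynomial time for rank-one representations. Maar~\cite{Maar} showed that the gap governing first-order methods for this problem necessarily depends on the magnitude of the weight. Iwamasa~\cite{Iwamasa} bounded the blow-up size needed for the nc-rank by the ranks of the coefficient matrices.

Several of our ingredients have precedents. The augmenting sequences are those of the Wong-sequence method~\cite{IKQS,IQS}, and we combine them with the dimension count in Flanders' theorem~\cite{Flanders}. The resulting Proposition~\ref{prop:augment} can be viewed as a constructive counterpart of Crawley-Boevey's estimate for homomorphisms to a general quiver representation~\cite{CB}. The compression is in the spirit of the sparse connectivity certificates of Nagamochi and Ibaraki~\cite{NI}. Cost scaling with Frank-Tardos rounding was applied to Dieudonn\'e determinants by Hirai and Ikeda~\cite{HiraiIkeda}. The hardness proof encodes arithmetic by incidences of subspaces, an idea going back to von Staudt.

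\paragraph{Notation.}
Let $[n]:=\{1,\ldots,n\}$, and let $\ZZ_+$ be the set of nonnegative integers. We write $U\leqslant V$ if $U$ is a vector subspace of $V$, and $U^\bot$ for the annihilator of $U\leqslant\KK^n$ under the standard bilinear form. For a matrix $A$, we write $A(U,V)=\{0\}$ if $u^\top Av=0$ for all $u\in U$, $v\in V$. A {\em matrix space} $\cB$ is a vector space of matrices, given by a spanning list. We let $\cB W:=\vecspan\{Cw \mid C\in\cB,\ w\in W\}$. The symbol $[P]$ for a statement $P$ is $1$ if $P$ holds and $0$ otherwise.

\section{Noncommutative determinants with capacities}\label{sec:prelim}
\subsection{Capacitated matrices}
We are given finitely many {\em row blocks} and {\em column blocks}. Each block $v$ has a size $n_v\geq1$ and an integer {\em capacity} $\mu_v\geq1$. Let $n:=\sum_v n_v$. For each $k\in[m]$, we are given a row block $i_k$, a column block $j_k$, a nonzero $n_{i_k}\times n_{j_k}$ matrix $A_k$ over $\KK$, and a weight $c_k\in\ZZ$. Let $X_k$ be a $\mu_{i_k}\times\mu_{j_k}$ matrix of new noncommutative variables, and define
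\[
A^{\{\mu\}}[c]:=\sum_{k=1}^m A_k\otimes X_k\,t^{c_k},
\]
where the $k$-th term is placed in block position $(i_k,j_k)$ and $t$ is a commuting variable. With one row block, one column block, and unit capacities, this is $A[c]$. If all $n_v=1$, it represents a transportation problem.

For such a matrix, $\varDelta_\ell$ denotes the maximum of $\deg\Det$ over the $\ell\times\ell$ submatrices, where $\Det$ is the Dieudonn\'e determinant and the degree is taken in $t$; see \cite{Hirai19,HIOS}. We let $\varDelta_0:=0$ and $\varDelta_{\max}:=\max_\ell\varDelta_\ell$. Recall that $\varDelta_\ell$ is finite exactly when $\ell$ is at most the nc-rank, and that it is then $0$ for $c=0$. The nc-rank equals $\varDelta_{\max}$ for the all-one weight.

\subsection{Duality theorem}
A {\em filtration} $U$ of a vector space is a chain $U^0\leqslant U^1\leqslant\cdots$ that eventually equals the whole space. Let $|U|:=\sum_{\lambda\geq0}\codim U^\lambda$. A basis with potentials $\xi_u\in\ZZ_+$ on its vectors $u$ defines the filtration $U^\lambda=\vecspan\{u\mid\xi_u\leq\lambda\}$, and then $|U|=\sum_u\xi_u$. In these terms the duality theorem of \cite{HIOS} reads as follows. Rectangular matrices are covered by padding with zeros.

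\begin{Thm}[{\cite[Section 3.2.1]{HIOS}}]\label{thm:HIOS}
$\varDelta_\ell(A[c])$ is the infimum of $|U|+|V|+\ell\gamma$ over filtrations $U,V$ and integers $\gamma$ such that $A_k(U^\lambda,V^{\lambda'})=\{0\}$ whenever $\lambda+\lambda'+\gamma<c_k$. With $\gamma$ fixed to $0$, the minimum is $\varDelta_{\max}(A[c])$.
\end{Thm}

For a capacitated matrix, the dual does not need the copies.

\begin{Prop}\label{prop:dual}
$\varDelta_\ell(A^{\{\mu\}}[c])$ is equal to the optimal value of
\begin{eqnarray*}
\mbox{\rm (D)}\quad {\rm Min.} && \sum_v\mu_v|U_v|+\ell\gamma\\
{\rm s.t.} && A_k(U_{i_k}^\lambda,U_{j_k}^{\lambda'})=\{0\}\quad(k\in[m],\ \lambda+\lambda'+\gamma<c_k),\\
&& U_v:\mbox{a filtration of $\KK^{n_v}$ for each block $v$},\ \gamma\in\ZZ.
\end{eqnarray*}
With $\gamma$ fixed to $0$, the optimal value is $\varDelta_{\max}(A^{\{\mu\}}[c])$.
\end{Prop}
\begin{proof}
Apply Theorem~\ref{thm:HIOS} to $A^{\{\mu\}}[c]$. Its coefficient matrices are the $A_k\otimes E$, where $E$ is a matrix unit. A solution of (D) gives a solution of the same value, namely $\bigoplus_v U_v^\lambda\otimes\KK^{\mu_v}$, with $v$ running over the row blocks for $U$ and the column blocks for $V$. Conversely, let $U,V,\gamma$ be feasible. Let $U_v^\lambda$ be the sum of the projections of $U^\lambda$ (or of $V^\lambda$, for a column block) to the $\mu_v$ copies of $\KK^{n_v}$. The constraints for all matrix units $E$ together give the constraints of (D). Since $U^\lambda$ and $V^\lambda$ lie in the corresponding sums $\bigoplus_v U_v^\lambda\otimes\KK^{\mu_v}$, the objective value does not increase.
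\end{proof}

\subsection{Model of computation}
An algorithm over $\KK$ is {\em strongly polynomial} if the number of its operations is bounded by a polynomial in the number and the sizes of the input matrices, and all its integers have bit-length polynomial in the input length. The operations counted are arithmetic and zero tests in $\KK$, and the usual operations on integers. Over a finite field, such an algorithm is polynomial in the bit model. If $\KK$ is infinite, we assume that polynomially many distinct elements can be listed, which is automatic in characteristic $0$. We use the following rounding theorem.

\begin{Thm}[\cite{FT}]\label{thm:FT}
Given $w\in\ZZ^m$ and $N\geq1$, one can compute $\bar w\in\ZZ^m$ such that $w^\top y$ and $\bar w^\top y$ have the same sign for all $y\in\ZZ^m$ with $\|y\|_1\leq N$. The number of operations and the bit-length of $\bar w$ are polynomial in $m$ and $\log N$.
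\end{Thm}

\section{Maximum degrees of subdeterminants under capacities}\label{sec:main}
\begin{Thm}\label{thm:main}
There is a deterministic strongly polynomial algorithm over $\KK$ that, given $A_1,\ldots,A_m$ and given $\mu,c,\ell$ in binary, computes $\varDelta_\ell(A^{\{\mu\}}[c])$ and, if this value is finite, an optimal solution of {\rm (D)}. The same holds for $\varDelta_{\max}(A^{\{\mu\}}[c])$ and for the nc-rank.
\end{Thm}

The proof is given in Section~\ref{subsec:cost}. It rests on an unweighted problem, which we solve first.

\subsection{Minimization over vector subspaces}
Let $M:=\KK^n$ with $n\geq1$. For matrix spaces $\cB_k\leqslant\KK^{g_k\times n}$ $(k\in[m])$ and $p\in\ZZ_+^m$, $d\in\ZZ_+$, define
\begin{equation}\label{eqn:F}
F(W):=\sum_{k=1}^m p_k\dim\cB_kW-d\dim W\qquad(W\leqslant M).
\end{equation}
By shrinking the target spaces, we assume $\cB_kM=\KK^{g_k}$.

\begin{Thm}\label{thm:core}
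A minimizer of $F$ can be found in strongly polynomial time over $\KK$.
\end{Thm}

The algorithm keeps a {\em pair} $(\cB,a)$, consisting of a space $\cB$ of linear maps $M\to E=\KK^g$ and an integer $a\geq0$. Its {\em cut function} is
\[
f(W):=\dim\cB W-a\dim W.
\]
We identify $M^a=M\otimes\KK^a$ with the space of $n\times a$ matrices $u=(u_1\ \cdots\ u_a)$. A tuple $B=(B_1,\ldots,B_a)\in\cB^a$ is regarded as the linear map $M^a\to E$, $u\mapsto\sum_jB_ju_j$. It sends $W^a$ into $\cB W$, and hence
\begin{equation}\label{eqn:weak}
\dim\ker B\geq-f(W)\qquad(B\in\cB^a,\ W\leqslant M).
\end{equation}
Until the end of Section~\ref{subsub:proof}, we assume that $\KK$ has sufficiently (polynomially) many elements.

\subsubsection{Augmentation}
Equality need not be attainable in (\ref{eqn:weak}). The point of the next proposition is that the gap can be made independent of $a$ and $g$.

\begin{Prop}\label{prop:augment}
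Given a pair $(\cB,a)$, one can find $B\in\cB^a$ and $W\leqslant M$ with
\[
\dim\ker B\leq-f(W)+2n^3,
\]
using a number of field operations polynomial in $n,a,g$ and the length of the list for $\cB$.
\end{Prop}

We use a standard fact on matrix pencils; see \cite{IKQS}.

\begin{Lem}\label{lem:pencil}
Let $B,Z$ be matrices of the same size. Suppose that vectors $u^1,\ldots,u^q$ satisfy $Bu^1=0$, $Bu^{i+1}=Zu^i$ for $i<q$, and $Zu^q\notin\im B$. Then $\rank(B+\tau Z)>\rank B$ for all but at most $\rank B$ nonzero values $\tau\in\KK$.
\end{Lem}
\begin{proof}
We have $(B+\tau Z)\sum_i(-\tau)^{i-1}u^i=\tau(-\tau)^{q-1}Zu^q$. So $Zu^q\in\im(B+\tau Z)$ for $\tau\neq0$. Let $Bx_1,\ldots,Bx_\rho$ be a basis of $\im B$. The $\rho+1$ vectors $(B+\tau Z)x_1,\ldots,(B+\tau Z)x_\rho,Zu^q$ are independent at $\tau=0$. Hence one of their maximal minors is a nonzero polynomial in $\tau$ of degree at most $\rho$.
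\end{proof}

\begin{Lem}\label{lem:greedy}
In a matrix space $\cU\leqslant\KK^{n\times a}$, one can find, with polynomially many field operations, a matrix $u$ such that $\dim\cU\leq a\rank u+n^2/4$.
\end{Lem}
\begin{proof}
Start with $u=0$. While some basis element $u'$ of $\cU$ does not map $\ker u$ into $\im u$, increase the rank of $u$ by Lemma~\ref{lem:pencil} with $q=1$. At the end, every element of $\cU$ maps $\ker u$ into $\im u$. For $\rho=\rank u$, the matrices with this property form a space of dimension $na-(n-\rho)(a-\rho)=a\rho+\rho(n-\rho)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:augment}]
Start with $B=0$. We describe a search that either increases the rank of $B$ or finds the required $W$. It is repeated at most $an+1$ times.

The search constructs matrices $u^1,u^2,\ldots\in M^a$. Let $W_i$ be the column space of $u^i$, let $J_i\subseteq[a]$ index a basis among the columns of $u^i$, and let $W_0:=\{0\}$. Suppose that $u^1,\ldots,u^q$ have been constructed, where $q\geq0$, and put $J:=J_1\cup\cdots\cup J_q$.

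Case 1: $\cB W_q\leqslant\im B$. Apply Lemma~\ref{lem:greedy} to
\[
\cU:=\{u\in M^a\mid Bu\in\cB W_q,\ u_j=0\ (j\in J)\}.
\]
If the resulting $u$ has rank greater than $\dim W_q$, set $u^{q+1}:=u$ and continue. The dimensions of the $W_i$ thus increase strictly, so that $q\leq n$ and $|J|\leq n^2$. Otherwise,
\[
\dim\ker B+\dim\cB W_q-n|J|\leq\dim\cU\leq a\dim W_q+n^2/4,
\]
and $W:=W_q$ is as required.

Case 2: There is $y^q\in\cB W_q\setminus\im B$. Then $q\geq1$. Put $y^i:=Bu^{i+1}\in\cB W_i$ for $1\leq i<q$, and note that $Bu^1=0$. We construct $Z\in\cB^a$ with $Zu^i=y^i$ for all $i\in[q]$. The matrix $u^i$ vanishes on the columns in $J_1\cup\cdots\cup J_{i-1}$. In particular, the sets $J_i$ are disjoint. Let $Z_j:=0$ for $j\notin J$, and choose $(Z_j)_{j\in J_i}$ in the order $i=q,q-1,\ldots,1$. We have
\[
Zu^i=\sum_{j\in J_i}Z_ju^i_j+\sum_{j\in J_{i+1}\cup\cdots\cup J_q}Z_ju^i_j.
\]
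The second sum is already fixed and lies in $\cB W_i$. The first can be made any element of $\cB W_i$, since its vectors $u^i_j$ span $W_i$. So $Z$ exists and is found by linear algebra. By Lemma~\ref{lem:pencil}, testing $an$ nonzero values of $\tau$ gives $B+\tau Z\in\cB^a$ of larger rank.
\end{proof}

\subsubsection{Compression}
Let $0\leq s\leq a$, and let $B'\in\cB^s$ be injective. The {\em contraction} of $(\cB,a)$ by $B'$ is the pair $(\pi\cB,a-s)$, where $\pi:E\to E/\im B'$ is the quotient map. It leaves $g-an$ unchanged. Its cut function $f'$ satisfies
\begin{equation}\label{eqn:contract}
f'(W)=f(W)-\bigl(\dim(\cB W\cap\im B')-s\dim W\bigr)\leq f(W),
\end{equation}
because $B'(W^s)\leqslant\cB W\cap\im B'$. We show that a suitable contraction makes $a$ small and preserves all small values of $f$.

\begin{Prop}\label{prop:compress}
Suppose that $B\in\cB^a$ with $\dim\ker B\leq\kappa$ is given. Let
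\[
a^*:=\kappa+(\kappa+1)n^5,\qquad s:=\max\{0,a-a^*\}.
\]
With polynomially many field operations, one can find an injective $B'\in\cB^s$ such that the contraction by $B'$ satisfies
\[
\min\{f(W),n\}\leq f'(W)\leq f(W)\qquad(W\leqslant M).
\]
\end{Prop}
\begin{proof}
We may assume $s>0$. If $u\in\ker B$ has $u_j\neq0$, then deleting $B_j$ from the tuple decreases the dimension of the kernel. So we obtain an injective subtuple of length $b\geq a-\kappa$. Use it to identify $E$ with $(M\otimes\KK^b)\oplus E'$. For every $x\in\KK^b$, the map $w\mapsto w\otimes x$ then belongs to $\cB$. In particular, $W\otimes\KK^b\leqslant\cB W$ for every $W$.

For $z\in E$, let $\hat z\in\KK^{n\times b}$ be its first component. For $C\in\cB$ and $y\in\KK^b$, let $C_y$ be the endomorphism $w\mapsto\widehat{Cw}\,y$ of $M$. Let $D:=(\kappa+1)n$. We construct $\{0\}=R_0\leqslant R_1\leqslant\cdots\leqslant R_D\leqslant\KK^b$ in $D$ rounds. In round $i$, consider
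\[
\cG_i:=\vecspan\{C_y\mid C\in\cB,\ y\in R_{i-1}^\bot\}.
\]
Choose at most $n^2$ pairs $(C,y)\in\cB\times R_{i-1}^\bot$ whose maps $C_y$ span $\cG_i$. Let $R_i$ be spanned by $R_{i-1}$ and the rows of $\widehat{Cw}$, for all chosen $C$ and all $w\in M$. Each $C$ adds at most $n^2$ dimensions. Hence $\dim R_D\leq Dn^4$ and $b-\dim R_D\geq s$.

Choose an $s$-dimensional $S\leqslant\KK^b$ with $S\cap R_D=\{0\}$. Let $B'$ consist of the maps $w\mapsto w\otimes x$ for $x$ in a basis of $S$. Then $B'$ is injective and $\im B'=M\otimes S$. Fix $W\leqslant M$.

Case 1: $\cG_DW\leqslant W$. Let $z\in\cB W\cap(M\otimes S)$. For $y\in R_D^\bot\leqslant R_{D-1}^\bot$ we have $\hat zy\in\cG_DW\leqslant W$, and for $y\in S^\bot$ we have $\hat zy=0$. Since $R_D^\bot+S^\bot=\KK^b$, all columns of $\hat z$ lie in $W$. Thus $z\in W\otimes S$, and $f'(W)=f(W)$ by (\ref{eqn:contract}).

Case 2: $\cG_DW\not\leqslant W$. Since $\cG_i\geqslant\cG_D$, each round $i$ has a chosen pair $(C,y_i)$ and a vector $w\in W$ such that $z_i:=Cw\in\cB W$ satisfies $\hat z_iy_i\notin W$. The rows of $\hat z_i$ lie in $R_i$, so $\hat z_jy_i=0$ for $j<i$. We claim that $z_1,\ldots,z_D$ are linearly independent modulo
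\[
L:=W\otimes\KK^b+M\otimes S.
\]
Suppose that $\sum_i\lambda_iz_i\in L$. Apply to the rows a projection $\KK^b\to R_D$ that kills $S$. It fixes every $\hat z_i$, and so all columns of $\sum_i\lambda_i\hat z_i$ lie in $W$. If $i$ is the last index with $\lambda_i\neq0$, multiplication by $y_i$ gives $\hat z_iy_i\in W$, a contradiction. This proves the claim.

We have $L\leqslant\cB W+M\otimes S$ and $\dim L=ns+(b-s)\dim W$. Therefore $\dim\pi\cB W\geq(b-s)\dim W+D$, and
\[
f'(W)\geq D-(a-b)\dim W\geq D-\kappa n=n.\qedhere
\]
\end{proof}

\subsubsection{The Capacity-Scaling algorithm}\label{subsub:scaling}
We first decide whether $F\geq0$, assuming $F(M)=0$. Let
\[
\theta:=n+\sum_kg_k,\qquad\kappa:=\theta+2n^3.
\]
Multiply $p$ and $d$ by $\kappa n+1$. Then every value of $F$ is a multiple of $\kappa n+1$. Let $F_\nu$ be the function (\ref{eqn:F}) with $\lfloor p_k/2^\nu\rfloor$ and $\lfloor d/2^\nu\rfloor$ in place of $p_k$ and $d$. Then $F_0=F$, and
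\begin{equation}\label{eqn:round}
-n\leq2^{-\nu}F-F_\nu\leq\theta,\qquad F_\nu-2F_{\nu+1}\geq-n.
\end{equation}
For matrix spaces $\cB,\cB'$ with domain $M$, let $\cB\oplus\cB'$ be the space of all maps $w\mapsto(Cw,C'w)$ with $C\in\cB$, $C'\in\cB'$. It satisfies $(\cB\oplus\cB')W=\cB W\oplus\cB'W$.

\begin{description}
\item[Algorithm: Capacity-Scaling]
\item[Input:] A function $F$ as above, with $F(M)=0$.
\item[Output:] A subspace $W$ with $F(W)<0$, or the assertion $F\geq0$.
\item[0:] Let $T$ be the maximum bit-length of $p_1,\ldots,p_m,d$. Start from the pair with $g=a=0$. Perform steps 1--3 for $\nu=T-1,\ldots,1,0$, and then assert $F\geq0$.
\item[1:] Replace $\cB$ by the direct sum of two copies of $\cB$ and of those $\cB_k$ for which $\lfloor p_k/2^\nu\rfloor$ is odd. Replace $a$ by $2a+1$ if $\lfloor d/2^\nu\rfloor$ is odd, and by $2a$ otherwise.
\item[2:] Find $B$ and $W$ by Proposition~\ref{prop:augment}. If $f(W)<-\theta$, output $W$ and stop.
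\item[3:] Now $\dim\ker B\leq\kappa$. Contract the pair by Proposition~\ref{prop:compress}, and reduce the list for $\cB$ to a basis.
\end{description}

\begin{Prop}\label{prop:scaling}
{\bf Capacity-Scaling} is correct. Each of its $T$ phases uses a number of field operations polynomial in the number and the sizes of the input matrices.
\end{Prop}
\begin{proof}
We claim that, after steps 1 and 3 of phase $\nu$,
\begin{equation}\label{eqn:invariant}
\min\{F_\nu,n\}\leq f\leq F_\nu.
\end{equation}
Initially this holds with $\nu=T$, as $f=F_T=0$. Step 1 replaces $f$ by $2f+(F_\nu-2F_{\nu+1})$. By induction this is at most $F_\nu$, and at least
\[
\min\{2F_{\nu+1},2n\}+(F_\nu-2F_{\nu+1})\geq\min\{F_\nu,n\},
\]
where we use (\ref{eqn:round}). Step 3 preserves (\ref{eqn:invariant}) by Proposition~\ref{prop:compress}.

If the algorithm outputs $W$, then $F_\nu(W)<-\theta$ by (\ref{eqn:invariant}), and $F(W)<0$ by (\ref{eqn:round}). If it passes step 2 of phase $0$, then $F\geq f\geq-\kappa$ by (\ref{eqn:invariant}) and (\ref{eqn:weak}). Since the values of $F$ are multiples of $\kappa n+1$, we get $F\geq0$.

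We always have $a\leq2a^*+1$. By induction, $g-an=F_\nu(M)$ after steps 1 and 3, and $F_\nu(M)\leq n$ by (\ref{eqn:round}) and $F(M)=0$. Hence $g\leq(a+1)n$ and $\dim\cB\leq gn$. So all pairs have polynomial size.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:core}}\label{subsub:proof}
A difference $F(W)-F(W')$ is the inner product of $(p,d)$ with an integer vector of $\ell_1$-norm at most $n+\sum_kg_k$. By Theorem~\ref{thm:FT}, we may therefore assume that the bit-length of $(p,d)$ is polynomial in the dimensions. The rounding preserves nonnegativity.

For $\beta\in\ZZ_+$, we test whether $F\geq-\beta$ as follows. If $F(M)<-\beta$, then $M$ is a witness to the contrary. Otherwise consider
\[
F^\beta(W):=F(W)+\beta\,[W\neq\{0\}]-(F(M)+\beta)\,[W=M].
\]
This function is again of the form (\ref{eqn:F}). Indeed, $[W\neq\{0\}]=\dim\mathcal{C}W$ for $\mathcal{C}=\KK^{1\times n}$. Also $n\dim W-[W=M]=\dim\mathcal{C}'W$, where $\mathcal{C}'$ consists of the maps $w\mapsto w\otimes x$ $(x\in\KK^n)$ into the quotient of $M\otimes\KK^n$ by the line through the identity matrix. The function $F^\beta$ vanishes at $\{0\}$ and $M$, and equals $F+\beta$ elsewhere. So {\bf Capacity-Scaling} either certifies $F\geq-\beta$ or finds $W$ with $F(W)<-\beta$. Binary search gives the least $\beta\leq dn$ with $F\geq-\beta$. If $\beta=0$, then $\{0\}$ is a minimizer. Otherwise the witness for $\beta-1$ is a minimizer.

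Finally, suppose that $\KK$ is a finite field with too few elements. Run the algorithm over an extension field of polynomial cardinality, which can be constructed by exhaustive search. The function $F$ on subspaces over the extension is submodular and invariant under the Galois group. Hence the intersection of the conjugates of a minimizer is a Galois-invariant minimizer. Its reduced echelon basis has entries in $\KK$. \qed

\begin{Rem}\label{rem:extension}
For rational input, the algorithm run over $\RR$ never leaves $\QQ$. Hence $\min F$ is the same over $\QQ$ and over $\RR$.
\end{Rem}

\subsection{Quiver representations}
A {\em quiver representation} consists of vector spaces $M_v$ for the vertices $v$ of a directed graph and linear maps $C_e:M_{e^-}\to M_{e^+}$ for its arcs $e$. A {\em subrepresentation} is a tuple of subspaces $W_v\leqslant M_v$ with $C_eW_{e^-}\leqslant W_{e^+}$ for all $e$.

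\begin{Cor}\label{cor:quiver}
For any quiver representation and any integer weights $\sigma_v$, a subrepresentation minimizing $\sum_v\sigma_v\dim W_v$ can be found in strongly polynomial time over $\KK$.
\end{Cor}
\begin{proof}
Discard the vertices with $M_v=\{0\}$. Let $M:=\bigoplus_vM_v$, with projections $\pi_v$. For $W\leqslant M$, put $W_v:=\pi_vW$. Let $\Lambda:=1+\sum_v|\sigma_v|\dim M_v$ and $d:=\Lambda(1+\mbox{number of arcs})$, and consider
\[
\sum_v\sigma_v\dim W_v+\Lambda\sum_e\bigl(\dim(C_eW_{e^-}+W_{e^+})-\dim W_{e^+}\bigr)+d\Bigl(\sum_v\dim W_v-\dim W\Bigr).
\]
Here $C_eW_{e^-}+W_{e^+}$ is the image of $W$ under the matrix space spanned by $C_e\pi_{e^-}$ and $\pi_{e^+}$. The total coefficient of each $\dim W_v$ is nonnegative. So this function has the form (\ref{eqn:F}). The two penalty terms are nonnegative, and they vanish exactly when $W=\bigoplus_vW_v$ is a subrepresentation. Any other $W$ has a positive value, whereas $W=\{0\}$ has value $0$. Now apply Theorem~\ref{thm:core}.
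\end{proof}

In particular, we can test King's criterion for $\sigma$-semistability~\cite{King}, which asks that $\sum_v\sigma_v\dim W_v$ be zero for the whole representation and nonpositive for all subrepresentations.

\subsection{Linear symbolic monomial matrices}\label{subsec:cost}
We return to the setting of Section~\ref{sec:prelim}. We treat $\varDelta_\ell$. The argument for $\varDelta_{\max}$ is the same with $\gamma$ fixed to $0$, and it computes the nc-rank. So we may assume that $\ell$ is at most the nc-rank. Then (D) has an optimal solution for every $c$.

\subsubsection{Apartments and proximity}
An {\em apartment} $\Sigma$ is a choice of a basis $\Sigma_v$ of $\KK^{n_v}$ for every block $v$. It {\em contains} a solution of (D) if every $U_v^\lambda$ is spanned by a subset of $\Sigma_v$. In terms of potentials, the feasible solutions contained in $\Sigma$ are the integer points $z=(\xi,\gamma)$ of the following linear program in $n+1$ variables:
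\begin{eqnarray*}
\mbox{LP}(\Sigma,c)\quad{\rm Min.} && \sum_v\mu_v\sum_{u\in\Sigma_v}\xi_u+\ell\gamma\\
{\rm s.t.} && \xi_u+\xi_{u'}+\gamma\geq c_k\quad(k\in[m],\ u\in\Sigma_{i_k},\ u'\in\Sigma_{j_k}:u^\top A_ku'\neq0),\\
&& \xi\geq0.
\end{eqnarray*}
The multiset of potentials of a solution does not depend on the apartment containing it. Apart from the rows for $\xi\geq0$, the constraint matrix is the incidence matrix of a union of two laminar families. So it is totally unimodular~\cite[Chapter 41]{SchrijverCO}. Any two flags in a vector space have a common adapted basis, and hence any two solutions lie in a common apartment. Consequently:
\begin{itemize}
\item[($*$)] A solution of (D) is optimal if and only if it is optimal in LP$(\Sigma,c)$ for every apartment $\Sigma$ containing it.
\end{itemize}

\begin{Lem}\label{lem:proximity}
Let $z'$ be optimal for the weight $c'$, and let $\|c-2c'\|_\infty\leq1$. Then there are an optimal solution $z$ for $c$ and an apartment containing $z$ and $z'$ in which $\|z-2z'\|_\infty\leq n+1$.
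\end{Lem}
\begin{proof}
Take an apartment $\Sigma$ containing $z'$ and some optimal solution for $c$. By ($*$), the vector $2z'$ is optimal in LP$(\Sigma,2c')$. We use the sensitivity theorem of Cook, Gerards, Schrijver, and Tardos~\cite{CGST}. It says that, for a totally unimodular LP in $N$ variables, if the right-hand side changes by at most $1$ in each entry and the optimum stays finite, then every old optimal solution is within $\ell_\infty$-distance $N$ of a new one. So LP$(\Sigma,c)$ has an optimal solution in the box of radius $n+1$ around $2z'$. Adding the box constraints preserves total unimodularity, so this solution can be taken integral. It is optimal for (D) by the choice of $\Sigma$.
\end{proof}

\begin{Lem}\label{lem:levels}
Given $\gamma$ and a set $\Xi=\{\lambda_0<\cdots<\lambda_q\}\subseteq\ZZ_+$ with $\lambda_q+\gamma\geq\max_kc_k$, one can find a best solution of {\rm (D)} with this $\gamma$ and with all potentials in $\Xi$. The algorithm is strongly polynomial, with a bound that is also polynomial in $q$.
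\end{Lem}
\begin{proof}
Such a solution is given by chains $U_v^{\lambda_0}\leqslant\cdots\leqslant U_v^{\lambda_q}=\KK^{n_v}$. No constraint involves the level $\lambda_q$, and
\[
|U_v|=\lambda_qn_v-\sum_{h<q}(\lambda_{h+1}-\lambda_h)\dim U_v^{\lambda_h}.
\]
For $h<q$, let $W_{v,h}:=U_v^{\lambda_h}$ if $v$ is a row block, and $W_{v,h}:=(U_v^{\lambda_h})^\bot$ if $v$ is a column block. The constraints of (D) become $A_k^\top W_{i_k,h}\leqslant W_{j_k,h'}$ for $\lambda_h+\lambda_{h'}+\gamma<c_k$. The chain conditions are inclusions under identity maps. So the solutions are the subrepresentations of a quiver representation, and the objective is affine in their dimensions. Apply Corollary~\ref{cor:quiver}.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:main}}
Let $c^\nu$ be $c/2^\nu$ rounded toward zero, so that $\|c^\nu-2c^{\nu+1}\|_\infty\leq1$. For $2^\nu>\|c\|_\infty$ we have $c^\nu=0$, and the zero solution is optimal. Given an optimal solution $(\xi',\gamma')$ for $c^{\nu+1}$, we obtain one for $c^\nu$ as follows. For each integer $\gamma$ with $|\gamma-2\gamma'|\leq n+1$, apply Lemma~\ref{lem:levels} to the set $\Xi$ of nonnegative integers within distance $n+1$ of some $2\xi'_u$, together with $\max\{0,\max_kc_k^\nu-\gamma\}$. By Lemma~\ref{lem:proximity}, the best of these $2n+3$ solutions is optimal. The bit-lengths of the potentials grow by $O(\log n)$ per phase. Thus (D) is solved in $O(1+\log(1+\|c\|_\infty))$ strongly polynomial phases.

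It remains to remove the dependence on $c$. Round $c$ to $\bar c$ by Theorem~\ref{thm:FT} with $N=3n+4$, and solve (D) for $\bar c$ as above. Let $\Sigma$ be an apartment containing the optimal solution. Compute an optimal vertex $\bar z$ of LP$(\Sigma,\bar c)$ by Tardos' strongly polynomial algorithm~\cite{Tardos}. By total unimodularity, a basis for this vertex expresses it as $\bar z=P\bar c$, where $P$ is an integer matrix whose rows have $\ell_1$-norm at most $n+1$. We claim that $z:=Pc$ is optimal for $c$.

By the choice of $N$, each of the expressions $\xi_u$, $\xi_u-\xi_{u'}$, and $\xi_u+\xi_{u'}+\gamma-c_k$ has the same sign at $(z,c)$ as at $(\bar z,\bar c)$. So $z$ and $\bar z$ define the same flags and lie in the same apartments. In any such apartment $\Sigma'$, corresponding coordinates of $z$ and $\bar z$ are given by the same row of $P$. Hence $z$ is feasible in LP$(\Sigma',c)$, with the same tight constraints as $\bar z$ has in LP$(\Sigma',\bar c)$. The two programs have the same objective, and $\bar z$ is optimal by ($*$). So $z$ is optimal in LP$(\Sigma',c)$, and the claim follows from ($*$). \qed

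\section{Applications}\label{sec:appl}
The bit complexity over $\QQ$ will be described by two problems. In ACIT, one asks whether a division-free arithmetic circuit over $\ZZ$ computes the zero polynomial. In EquSLP, one asks whether a straight-line program, which starts from $1$ and uses $+,-,\times$, computes the integer $0$. These problems are polynomial-time many-one equivalent~\cite{ABKM} and belong to coRP~\cite{IM}. If they belong to NP, then either NEXP $\not\subseteq$ P/poly or the permanent has no polynomial-size arithmetic circuits~\cite{KI}.

\subsection{Fractional subspace packing}
For subspaces $H_1,\ldots,H_m\leqslant\KK^n$, the {\em fractional subspace packing polytope}~\cite{Hirai26} consists of all $y\in\RR^m_+$ with
\[
\sum_ky_k\dim(X\cap H_k)\leq\dim X\qquad(X\leqslant\KK^n).
\]
If all $H_k$ are $2$-dimensional, it is the fractional linear matroid matching polytope treated in~\cite{HIOS}. We call its face $\sum_ky_k\dim H_k=n$ the {\em perfect face}.

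\begin{Thm}\label{thm:packing}
For subspaces of arbitrary dimensions, exact separation and linear optimization over the fractional subspace packing polytope, and over its perfect face, are strongly polynomial over $\KK$. For $\KK=\QQ$, they are solvable in the bit model in deterministic polynomial time with an {\rm EquSLP} oracle, and hence in randomized polynomial time with bounded error.
\end{Thm}
\begin{proof}
Let $B_k$ be a matrix of full row rank with row space $H_k$. Write a nonnegative query point as $y=p/d$, and let $F$ be the function (\ref{eqn:F}) for $\cB_k=\KK B_k$. Put
\begin{equation}\label{eqn:G}
G(X):=d\dim X-\sum_kp_k\dim(X\cap H_k).
\end{equation}
From $\dim B_kW=\dim H_k-\dim(W^\bot\cap H_k)$, we get $G(W^\bot)=F(W)-F(M)$. So Theorem~\ref{thm:core} finds a most violated inequality.

All inequalities have integer coefficients in $[0,n]$, so the vertices have polynomial bit-length. By Theorem~\ref{thm:FT}, we can round the objective to polynomial bit-length without changing the optimal vertices. The ellipsoid method~\cite{GLS} then solves the optimization problem with polynomially many separation calls.

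Over $\QQ$, represent each field element by straight-line programs for a numerator and a denominator. Each arithmetic operation adds a constant number of instructions, and each zero test is an EquSLP query.
\end{proof}

Over $\QQ$, the separation algorithm outputs the violated inequality explicitly, but it describes the subspace $X$ by straight-line programs. Remark~\ref{rem:size} shows that a basis in binary cannot be expected.

\subsection{Brascamp-Lieb inequality}
Let $B_k:\RR^n\to\RR^{g_k}$ $(k\in[m])$ be surjective linear maps. The BL-polytope is the set of $y\in\RR_+^m$ for which
\[
\int_{\RR^n}\prod_k\varphi_k(B_kx)^{y_k}\,{\rm d}x\leq C\prod_k\Bigl(\int_{\RR^{g_k}}\varphi_k\Bigr)^{y_k}
\]
holds, with a finite constant $C$, for all nonnegative measurable functions $\varphi_k$. It has {\em rank $r$} if $g_k=r$ for all $k$.

\begin{Thm}[\cite{BCCT}]
A vector $y\in\RR^m_+$ belongs to the BL-polytope if and only if $\sum_ky_kg_k=n$ and $\sum_ky_k\dim B_kW\geq\dim W$ for all $W\leqslant\RR^n$.
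\end{Thm}

For $y=p/d$, these conditions say that $F(M)=0$ and $F\geq0$. Equivalently, $G(M)=0$ and $G\geq0$, where $H_k$ is the row space of $B_k$. So the BL-polytope is the perfect face above. By Remark~\ref{rem:extension}, Theorem~\ref{thm:packing} applies to it for rational $B_k$. In the {\em membership problem}, both the $B_k$ and $y$ are rational and written in binary.

\begin{Thm}\label{thm:BL}
The membership problem of BL-polytopes is polynomial-time many-one equivalent to the complement of {\rm EquSLP}. The same holds for rank-$r$ BL-polytopes, for every fixed $r\geq3$. In particular, these problems are in {\rm RP}. They are in {\rm P} if and only if {\rm ACIT} is in {\rm P}, and they are in {\rm coNP} if and only if {\rm ACIT} is in {\rm NP}.
\end{Thm}

We prove the two reductions in turn.

\subsubsection{Reduction to identity testing}
Scale the $B_k$ to integer matrices. If $y\not\geq0$ or $F(M)\neq0$, we output a fixed no-instance. Otherwise, normalize $p,d$ as in Section~\ref{subsub:scaling}. We run {\bf Capacity-Scaling} symbolically, with indeterminates in place of its choices.

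We make one change: in the last phase, we contract with $s:=\max\{0,a-\kappa\}$. If $F\geq0$, an injective $B'$ of this length exists, by the first step in the proof of Proposition~\ref{prop:compress}. The numbers $g,a,s$ of all phases depend only on $n,g_k,p,d$, and are computed in advance. If $sn>g$ in some phase, then $F\not\geq0$, and we output a no-instance.

The symbolic run keeps a list of $g\times n$ matrices whose entries are polynomials. A phase performs step 1 on this list, and then does the following.
\begin{itemize}
\item Form $s+gn$ linear combinations of the list, with new indeterminates as coefficients. Let $B'$ be the $g\times sn$ matrix formed by the first $s$ of them.
\item Take a $g\times(g-sn)$ matrix $Y$ of new indeterminates, and record $\det(B'\ Y)$.
\item Multiply the other $gn$ combinations from the left by the last $g-sn$ rows of the adjugate of $(B'\ Y)$. The results form the new list.
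\end{itemize}
Let $\Pi$ be the product of the recorded determinants. Determinants and adjugates have division-free circuits of polynomial size~\cite{Berkowitz}. So a circuit for $\Pi$ can be constructed in polynomial time.

If $\det(B'\ Y)\neq0$ at a rational point, then $B'$ is injective there, and the indicated rows of the adjugate form a surjection with kernel $\im B'$. The phase thus contracts by $B'$ and passes to a subspace of the resulting matrix space. Neither operation increases the cut function. So if $\Pi\neq0$, we obtain a final pair with $f\leq F$ and $a\leq\kappa$. Then $F\geq-\kappa n$, and $F\geq0$ by the normalization.

Conversely, suppose that $F\geq0$. Then {\bf Capacity-Scaling} does not stop in step 2. In each phase, give the indeterminates values that produce its tuple $B'$, a spanning list of $\cB$, and a complement $Y$ of $\im B'$. At this point $\Pi$ does not vanish. Hence $y$ is in the BL-polytope if and only if $\Pi\neq0$.

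\subsubsection{Reduction from identity testing}
Consider a straight-line program with values $x_0=1,x_1,\ldots,x_N$. By inserting copies, we assume that each instruction $v\in[N]$ is either $x_v=x_i$ with $i<v$, or $x_v=x_i\circ x_j$ with distinct $i,j<v$ and $\circ\in\{+,-,\times\}$. We construct a function $G$ of the form (\ref{eqn:G}), with $G(M)=0$, such that $G\geq0$ if and only if $x_N\neq0$.

\paragraph{Gates.}
Let $M:=M_0\oplus\cdots\oplus M_N$ with $M_v=\RR^2$, and let $L_x\leqslant\RR^2$ be the line through $(1,x)$. Call $X\leqslant M$ {\em graded} if $X=\bigoplus_vX_v$ with $X_v\leqslant M_v$. The program is encoded by $X^*:=\bigoplus_vL_{x_v}$. For each instruction $v$, define a subspace $H_v$, with free parameters $a,b,c\in\RR$, by
\[
\begin{array}{lll}
x_v=x_i: & H_v:=\{(a,b;\,a,b)\} & \leqslant M_i\oplus M_v,\\
x_v=x_i\pm x_j: & H_v:=\{(a,b;\,a,c;\,a,b\pm c)\} & \leqslant M_i\oplus M_j\oplus M_v,\\
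x_v=x_ix_j: & H_v:=\{(a,b;\,b,c;\,a,c)\} & \leqslant M_i\oplus M_j\oplus M_v.
\end{array}
\]
For graded $X$, let $\psi_v(X):=\sum_u\dim X_u-2\dim(X\cap H_v)$, where $u$ runs over $v$ and its operands. Then $|\psi_v|\leq6$ and $\psi_v(\{0\})=\psi_v(M)=0$. Since $\dim(X^*\cap H_v)=1$, the value $\psi_v(X^*)$ is $0$ for a copy and $1$ otherwise. In particular, it is known without evaluating the program.

\begin{Lem}\label{lem:gate}
Let $Y$ be one of $\{0\}$, $X^*$, $M$. If a graded $X$ agrees with $Y$ on the operands of $v$ and $X_v\neq Y_v$, then $\psi_v(X)\geq\psi_v(Y)+1$.
\end{Lem}
\begin{proof}
Let $H'$ consist of the vectors of $H_v$ whose operand components lie in $Y$. In each case, the definition of $H_v$ shows that the projection $H'\to M_v$ has image $Y_v$. If its kernel has dimension $e$, then $\dim(X\cap H_v)=e+\dim(X_v\cap Y_v)$ and $\dim(Y\cap H_v)=e+\dim Y_v$. Hence
\[
\psi_v(X)-\psi_v(Y)=\dim X_v+\dim Y_v-2\dim(X_v\cap Y_v)\geq1.\qedhere
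\]
\end{proof}

\paragraph{Weights.}
For $Z\leqslant\RR^2$, let $\phi_x(Z):=\dim Z-2\dim(Z\cap L_x)$. It is $0$ on $\{0\}$ and $\RR^2$, is $-1$ on $L_x$, and is $1$ on all other lines. Let $\epsilon_v:=16^{N+1-v}$ and $\tau:=1+\sum_{v=1}^N\epsilon_v\psi_v(X^*)$. For graded $X$, define
\[
G_0(X):=(2\epsilon_0+\tau)\phi_1(X_0)+\epsilon_0\phi_0(X_0)+\epsilon_0\phi_{-1}(X_0)+\sum_{v=1}^N\epsilon_v\psi_v(X)+\phi_0(X_N).
\]
Then $G_0(\{0\})=G_0(M)=0$. Also $G_0(X^*)=-1+\phi_0(L_{x_N})$, which is $0$ if $x_N\neq0$ and $-2$ if $x_N=0$.

\begin{Lem}\label{lem:lex}
$G_0(X)>0$ for every graded $X$ other than $\{0\}$, $X^*$, $M$.
\end{Lem}
\begin{proof}
Note that $1+\sum_{w=v+1}^N\epsilon_w<\epsilon_v/15$ for $0\leq v\leq N$. If $X_0$ is a line other than $L_1$, then the first three terms of $G_0(X)$ sum to at least $2\epsilon_0$, and the others to more than $-\epsilon_0$. Otherwise $X_0=Y_0$ for some $Y\in\{\{0\},X^*,M\}$. Let $v\geq1$ be the first index with $X_v\neq Y_v$. The terms preceding $\epsilon_v\psi_v$ agree on $X$ and $Y$. By Lemma~\ref{lem:gate}, the term $\epsilon_v\psi_v$ is larger on $X$ by at least $\epsilon_v$. The later terms are smaller by less than $12\epsilon_v/15$ in total. Thus $G_0(X)>G_0(Y)+\epsilon_v/5\geq-2+16/5>0$.
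\end{proof}

Collecting terms, write $G_0(X)=\sum_v\lambda_v\dim X_v-\sum_Hq_H\dim(X\cap H)$. Here $H$ runs over the $H_v$ and the four lines appearing in $G_0$, and $\lambda_v,q_H\in\ZZ_+$ have $O(N)$ bits. Let $d:=1+\sum_v\lambda_v+3\sum_Hq_H$. For arbitrary $X\leqslant M$, define
\[
G(X):=d\dim X-\sum_v(d-\lambda_v)\dim(X\cap M_v)-\sum_Hq_H\dim(X\cap H).
\]
This has the form (\ref{eqn:G}), with subspaces of dimension at most $3$ and weights at most $d$. On graded $X$ it equals $G_0$. If $X$ is not graded, then $\dim X>\sum_v\dim(X\cap M_v)$, and $G(X)\geq d-3\sum_Hq_H>0$. Therefore $G(M)=0$, and $G\geq0$ if and only if $x_N\neq0$. If $x_N=0$, then $X^*$ is the only subspace with $G<0$.

\paragraph{Equal ranks.}
Fix $r\geq3$. Let $H$ be one of the subspaces, with dimension $h<r$ and weight $q\leq d$. Enlarge the ambient space $M$ to $M\oplus\RR^r$. Let $E_1,\ldots,E_r\leqslant\RR^r$ be the coordinate subspaces given by the $r$ cyclic intervals of length $r-h$. Replace $H$ by the $r$ subspaces $H\oplus E_i$, each with weight $q/r$. Add the subspace $\RR^r$ with weight $d-q(r-h)/r$. All the new subspaces have dimension $r$. The new function $G'$ agrees with $G$ on subspaces of $M$, and $G'(M\oplus\RR^r)=G(M)=0$.

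For $X'\leqslant M\oplus\RR^r$, let $X:=X'\cap M$, and let $Y$ be the projection of $X'$ to $\RR^r$. Then $\dim X'=\dim X+\dim Y$, $\dim(X'\cap\RR^r)\leq\dim Y$, and $\dim(X'\cap(H\oplus E_i))\leq\dim(X\cap H)+\dim(Y\cap E_i)$. Hence
\[
G'(X')\geq G(X)+\frac qr\Bigl((r-h)\dim Y-\sum_i\dim(Y\cap E_i)\Bigr)\geq G(X).
\]
For the last inequality, note that $\dim(Y\cap E_i)$ is at most the number of pivot positions of $Y$ in the $i$-th interval, and that each position lies in $r-h$ intervals. So $G'\geq0$ if and only if $G\geq0$. Repeating this for each subspace of dimension less than $r$ gives a rank-$r$ instance of polynomial size. This completes the proof of Theorem~\ref{thm:BL}. \qed

\begin{Rem}\label{rem:size}
Take a program that computes $2^{2^k}$ by repeated squaring and then subtracts it from a copy. Every violating subspace of the resulting rank-$3$ instance meets one coordinate plane in the line through $(1,2^{2^k})$. So every rational basis of such a subspace has bit-length exponential in $k$.
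\end{Rem}

\begin{Rem}
A no-instance violates a defining inequality by an amount of polynomial bit-length. Hence Theorem~\ref{thm:BL} also settles the question, raised in \cite{HIOS}, of $\varepsilon$-approximate membership in time polynomial in the input length and $\log(1/\varepsilon)$. Such a randomized algorithm exists, and a deterministic one exists if and only if ACIT is in P.
\end{Rem}

\end{document}
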